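# Adaptive robust estimation of the noise level in the low-rank matrix model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $p\times n$ matrix of rank at most $r$ is observed in noise with independent entries of unknown variance $\sigma^2$ and unknown distribution. We show that the minimax relative error of estimation of $\sigma^2$ is of order $r/(\sqrt{np}\,\log^2(er))$, for all aspect ratios and all ranks up to a constant fraction of $\min(n,p)$. When $r\to\infty$ and $r=o(\min(n,p))$, we also find the exact constant, which is $\pi^2/8$. Nothing is assumed about the singular values or vectors of the signal. The rate and the constant are the same for Gaussian noise and for the class of all noise distributions with a bounded fourth moment, in contrast with the sparse vector model. The optimal rate is attained without knowledge of the rank. We obtain the same rate and constant in the spiked covariance model, and we find the minimax rate for the Frobenius norm of the signal when $\sigma$ is unknown.

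## 1. Introduction

The subject of this paper is the accuracy with which the noise level can be recovered from one noisy low-rank matrix. We observe

$$Y=\Theta+\sigma\Xi\in\mathbb R^{p\times n},\qquad \operatorname{rank}(\Theta)\le r, \tag{1}$$

where $\Theta$ and $\sigma>0$ are unknown. Transposing if necessary, we take $p\le n$, and we write $N=\sqrt{np}$. The entries $\xi_{ij}$ of $\Xi$ are independent but need not be identically distributed. Their joint law $P_\xi$ belongs to the class $\mathcal P_\kappa$ if

$$\mathbf E\xi_{ij}=0,\qquad \mathbf E\xi_{ij}^2=1,\qquad \mathbf E\xi_{ij}^4\le\kappa\qquad\text{for all } i,j.$$

We denote by $\mathcal G$ the class containing only the standard Gaussian law, so that $\mathcal G\subset\mathcal P_\kappa$ for $\kappa\ge3$.

Model (1) underlies principal component analysis and matrix denoising. An estimate of $\sigma^2$ is needed to choose the number of components, to shrink singular values, and to evaluate the explained variance. The difficulty comes from weak components. A singular value of $\Theta$ below $\sigma N^{1/2}$ typically creates no outlier in the spectrum of $Y$, and its energy can be mistaken for noise.

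For $\alpha\in(0,1/2)$, define the minimax error at confidence level $1-\alpha$ by

$$\mathcal R_\alpha(\mathcal P)=\inf\Big\{\delta>0:\ \inf_{\hat T}\sup_{P_\xi\in\mathcal P}\ \sup_{\sigma>0}\ \sup_{\operatorname{rank}(\Theta)\le r}\mathbf P\Big(\Big|\frac{\hat T}{\sigma^2}-1\Big|>\delta\Big)\le\alpha\Big\},$$

where $\hat T$ ranges over all estimators. Our main result is that, for fixed $\alpha$ and $\kappa\ge3$,

$$\mathcal R_\alpha(\mathcal G)\ \sim\ \mathcal R_\alpha(\mathcal P_\kappa)\ \sim\ \frac{\pi^2}{8}\,\frac{r}{\sqrt{np}\,\log^2 r}\qquad\text{as } r\to\infty,\ \ \frac rp\to0, \tag{2}$$

uniformly in $n\ge p$. We also prove matching non-asymptotic bounds for $1\le r\le\gamma p$, where $\gamma>0$ is a constant.

Our starting point is the work of Comminges, Collier, Ndaoud and Tsybakov [4]. They determined what ignorance of the noise level and of the noise distribution costs when the signal is an $s$-sparse vector in $\mathbb R^d$. Table 1 compares the two models.

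| | Sparse vector, Gaussian noise [4] | Sparse vector, unknown noise with tail index $a>4$ [4] | Low-rank matrix, noise in $\mathcal G$ or in $\mathcal P_\kappa$ |
|---|---|---|---|
| $\sigma^2$ | $\dfrac{s}{d\log(es^2/d)}$ | $(s/d)^{1-2/a}$ | $\dfrac{r}{\sqrt{np}\,\log^2(er)}$ |
| Euclidean norm of the signal | $\sqrt{\dfrac{s}{\log(es^2/d)}}$ | $\sqrt s\,(d/s)^{1/a}$ | $\dfrac{(np)^{1/4}\sqrt r}{\log(er)}$ |

*Table 1. Minimax rates for unknown $\sigma$. The sparse rates are shown for $s\ge\sqrt d$.*

We draw attention to three points.

- For sparse vectors, not knowing that the noise is Gaussian can cost a polynomial factor. For low-rank matrices, it does not even change the asymptotic constant.
- A signal of rank $r$ moves the ordered singular values by at most $r$ places, which suggests the rate $r/N$. The true rate is faster by a factor $\log^2(er)$. In particular, uniformly consistent estimation is possible for square matrices of rank $\gamma p$. On the other hand, the parametric rate $1/N$ is attainable only for bounded $r$.
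- The order four in the moment condition cannot be lowered. A matrix with $r$ nonzero entries has rank at most $r$, so Theorem 6 of [4] gives a lower bound of order $(r/np)^{1-2/a}$ under tails of index $a$. For $a<4$ and fixed $r$, this is much larger than $1/N$.

We end with related work. Estimators of $\sigma^2$ in model (1) or in the spiked covariance model were proposed by Kritchman and Nadler [10], Shabalin and Nobel [15], Gavish and Donoho [5], and Ke, Ma and Lin [8], among others. Passemier, Li and Yao [14] prove a central limit theorem for a bias-corrected maximum likelihood estimator when the number of spikes is fixed and the spikes are detectable. To our knowledge, the minimax rate for growing rank was unknown even for Gaussian noise. Kotekal and Gao [9] extend the Gaussian result of [4] within the sparse model.

The closest minimax results for matrices are those of Thépaut and Verzelen [16]. They estimate Schatten norms and singular values for known $\sigma$ using Hermite polynomials, and they treat even Schatten norms also under sub-Gaussian noise. Spectral deconvolution with known noise is studied in [1, 12], and [18] gives a numerical method for an unknown noise level.

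Our estimator inverts the finite free convolution of Marcus, Spielman and Srivastava [13], in the rectangular form of Gribinski and Marcus [6]. Heat flows applied to random characteristic polynomials were studied by Hall and Ho [7]. From Bordenave, Chafaï and García-Zelada [2] we take the idea of controlling a characteristic polynomial outside a disc through its second moment. The lower bound uses approximate moment matching, in the tradition of [11, 3, 16].

**Notation.** For a $p\times n$ matrix $A$, let $\lambda_1(A)\ge\dots\ge\lambda_p(A)$ be the eigenvalues of $AA^\top$, and put $x_i(A)=\lambda_i(A)/N$. We often use Weyl's inequality:

$$\operatorname{rank}(A-B)\le r\quad\Longrightarrow\quad\lambda_{i+r}(A)\le\lambda_i(B). \tag{3}$$

We write $\|\cdot\|_F$ for the Frobenius norm, $V$ for the total variation distance, and $d^2z$ for area measure on $\mathbb C$. Arguments lie in $(-\pi,\pi]$. Positive constants $c,C$ may change from line to line and never depend on $n,p,r,\Theta,\sigma$.

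## 2. Estimation of the characteristic polynomial

Let $q_A(z)=\det(zI_p-AA^\top)$. For $v\ge0$, define

$$Q_v(z;A)=\sum_{j=0}^p\frac{v^j}{j!}\,\mathcal D^jq_A(z),\qquad \mathcal D=z\frac{d^2}{dz^2}+(n-p+1)\frac d{dz}. \tag{4}$$

This is a monic polynomial of degree $p$, determined by the singular values of $A$. By Lemma 1 below, $Q_{\sigma^2}(z;Y)$ is an unbiased estimator of $q_\Theta(z)$ for every noise distribution in $\mathcal P_\kappa$.

Our main tool is a dimension-free bound on its relative error. Put

$$\mathcal O_\varepsilon=\{z\in\mathbb C:\ |z|\ge1+\varepsilon,\ |\arg z|\ge\varepsilon\},\qquad \mathsf r(A)=\sum_{i=1}^p\frac{x_i(A)}{1+x_i(A)}.$$

**Proposition 1.** *Let $0<\varepsilon\le1/5$. There exist $\gamma_1>0$ depending only on $\varepsilon$, and $C$ depending only on $(\varepsilon,\kappa)$, such that the following holds. If $P_\xi\in\mathcal P_\kappa$ and $A$ is a deterministic matrix with $\mathsf r(A)\le\gamma_1p$, then*

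$$\mathbf E\Big|\frac{Q_1(Nz;A+\Xi)}{q_A(Nz)}-1\Big|^2\le\frac C{|z|},\qquad z\in\mathcal O_\varepsilon .$$

The radius $1$ in $\mathcal O_\varepsilon$ corresponds to the detection threshold for one component. The fourth moment affects $C$ but not this radius. This is why the constant in (2) does not depend on $\kappa$.

## 3. Estimating the variance of the noise

### 3.1. A distribution-free adaptive estimator

The roots of $Q_v(\cdot\,;Y)$ are complex in general, so we need test functions defined on the plane. Fix $\eta\in(0,1/10]$, let $\omega=(1-\eta)e^{i\eta}$, and set

$$u(w)=\tfrac12\big[\operatorname{artanh}(\omega w)+\operatorname{artanh}(\bar\omega w)\big],\qquad g(y)=(1-\eta)\sin^2y+\eta\Big(1-\frac{\sin^2y}{y^2}\Big),$$

with the principal branch of artanh. For $T\ge1$, let

$$h_T(z)=T^{-2}g\big(Tu(\sqrt z)\big),\qquad z\in\Omega=\{|z|<1+2\eta\}\cup\{|\arg z|<\eta\}.$$

Fix smooth functions $\chi_1,\chi_2$ with values in $[0,1]$. The first equals $1$ on $[0,1+\eta]$ and vanishes beyond $1+3\eta/2$. The second equals $1$ on $[-\eta/2,\eta/2]$ and vanishes outside $[-3\eta/4,3\eta/4]$. Put

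$$\chi(z)=1-(1-\chi_1(|z|))(1-\chi_2(\arg z)),$$

and let $H_T=\chi\operatorname{Re}h_T$, extended by zero outside $\Omega$. If $\zeta_1(v),\dots,\zeta_p(v)$ are the roots of $Q_v(\cdot\,;Y)$, define

$$S_T(v)=\sum_{i=1}^pH_T\Big(\frac{\zeta_i(v)}{vN}\Big).$$

When $v=\sigma^2$, this statistic estimates a sum of at most $r$ terms, each lying in $[0,T^{-2}]$. When $v<\sigma^2$, the noise that has not been removed is counted as signal. The next proposition makes this precise.

**Proposition 2.** *There exist $\gamma_0\in(0,\eta/16]$ and $c_0>0$ depending only on $\eta$, and $C$ depending only on $(\eta,\kappa)$, with the following property. Let $\sigma=1$, $P_\xi\in\mathcal P_\kappa$, $1\le r\le\gamma_0p$, and $v=1-s/N$ with $0\le s\le\gamma_0p$. There is a random variable $K_v\ge0$ with $\mathbf EK_v^{4/3}\le C$ such that, for all $T\ge1$,*

$$(1-5\eta)\min\Big(s,\frac{c_0p}{T^2}\Big)-e^{\pi T/2}K_v\ \le\ S_T(v)\ \le\ \frac r{T^2}+Cs+e^{\pi T/2}K_v .$$

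To restrict the range of $v$, we use a trimmed mean. Let $\gamma\in(0,1/4]$ be a tuning parameter, let $k=\lfloor\gamma p\rfloor$, and put

$$\tilde\sigma^2=\frac1{n(p-2k)}\sum_{i=k+1}^{p-k}\lambda_i(Y).$$

**Proposition 3.** *If $P_\xi\in\mathcal P_\kappa$ and $1\le r\le\gamma p$, then $\mathbf E|\tilde\sigma^2/\sigma^2-1|\le6\sqrt{\kappa\gamma}\,p/N$.*

Set $\beta=\gamma^{1/3}$. For integers $T\ge1$, let

$$b_T=e^{(1+\eta)\pi T/2},\qquad\mathcal V_T=\{(1+b_T/N)^j:\ j\in\mathbb Z\},\qquad U_T(v)=\max(S_T(v),0)+b_T .$$

Call a pair $(T,v)$ *admissible* if

$$v\in\mathcal V_T,\qquad |v-\tilde\sigma^2|\le3\beta\,\frac pN\,\tilde\sigma^2,\qquad U_T(v)\le\frac{\beta p}{T^2}. \tag{5}$$

Our estimator is

$$\hat\sigma^2=\min_{(T,v)\text{ admissible}}\ v\Big(1+\frac{U_T(v)}{(1-7\eta)N}\Big), \tag{6}$$

with $\hat\sigma^2=\tilde\sigma^2$ if no pair is admissible. It does not use $r$. Computing it requires the singular values of $Y$ and the roots of $O(p)$ polynomials of degree $p$. Set

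$$\phi_r=\frac r{N\log^2(er)},$$

and note that $1/N\le2\phi_r$.

**Theorem 1.** *Let $\eta\in(0,1/10]$, $\kappa\ge1$ and $\alpha\in(0,1/2)$. There exist $\gamma\in(0,1/4]$ and $C>0$, depending only on $(\eta,\kappa,\alpha)$, such that for $1\le r\le\gamma p$, all $P_\xi\in\mathcal P_\kappa$, all $\sigma>0$ and all $\Theta$ of rank at most $r$,*

$$\mathbf P\Big(-\frac CN\le\frac{\hat\sigma^2}{\sigma^2}-1\le(1+50\eta)\frac{\pi^2}4\,\phi_r+\frac CN\Big)\ge1-\alpha .$$

The error is one-sided up to a parametric term. Thus $\hat\sigma^2$ also provides an upper confidence bound for $\sigma^2$ that requires no knowledge of the rank.

### 3.2. The lower bound and the exact constant

**Theorem 2.** *Let $\alpha\in(0,1/2)$. There is $c>0$ depending only on $\alpha$ such that $\mathcal R_\alpha(\mathcal G)\ge c\,\phi_r$ for all $1\le r\le p\le n$. Moreover, as $r\to\infty$, uniformly in $n\ge p\ge r$,*

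$$\mathcal R_\alpha(\mathcal G)\ge\Big(\frac{\pi^2}8-o(1)\Big)\phi_r .$$

If the bound $r$ is known, we can centre the interval in Theorem 1 by using $\hat\sigma^2/(1+\pi^2\phi_r/8)$. With probability at least $1-\alpha$, its relative error is at most $(1+100\eta)\pi^2\phi_r/8+C/N$. Since $\eta$ is arbitrary and $N\phi_r\to\infty$ as $r\to\infty$, we obtain the main result.

**Theorem 3.** *Let $\kappa\ge3$ and $\alpha\in(0,1/2)$. There exist $c,C,\gamma>0$ depending only on $(\kappa,\alpha)$ such that, for $1\le r\le\gamma p$,*

$$c\,\phi_r\le\mathcal R_\alpha(\mathcal G)\le\mathcal R_\alpha(\mathcal P_\kappa)\le C\phi_r .$$

*Furthermore, the asymptotic equivalence (2) holds.*

In the regime of (2), the adaptive estimator (6) is within a factor $2+100\eta+o(1)$ of the minimax error.

### 3.3. The spiked covariance model

Suppose now that we observe $m$ independent vectors with law $\mathcal N(0,\Gamma+\sigma^2I_d)$, where $\Gamma$ is an unknown positive semidefinite matrix of rank at most $r$. Put $p=\min(d,m)$ and $n=\max(d,m)$. Define $\mathcal R_\alpha^{\rm cov}$ as before, with the supremum taken over $\Gamma$ and $\sigma$.

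**Theorem 4.** *Theorems 2 and 3 remain true with $\mathcal R_\alpha^{\rm cov}$ in place of $\mathcal R_\alpha(\mathcal G)$. The estimator (6) satisfies the bound of Theorem 1 with $\kappa=3$.*

The exact constant for $r$ proportional to $p$, and the rate for $r>\gamma p$, are not determined here.

## 4. Estimation of the Frobenius norm

Define $\mathcal R^*_\alpha(\mathcal P)$ in the same way as $\mathcal R_\alpha(\mathcal P)$, with the loss $|\hat T-\|\Theta\|_F|/\sigma$. When $\sigma$ is known, the minimax rate is $(np)^{1/4}$ for every rank [16]. When $\sigma$ is unknown, the rate grows with the rank. Let

$$\phi_r^*=\frac{(np)^{1/4}\sqrt r}{\log(er)},\qquad \hat F=\big(\|Y\|_F^2-np\,\hat\sigma^2\big)_+^{1/2}.$$

**Theorem 5.** *Let $\kappa\ge3$ and $\alpha\in(0,1/2)$. There exist $c,C,\gamma>0$ depending only on $(\kappa,\alpha)$ such that, for $1\le r\le\gamma p$,*

$$c\,\phi^*_r\le\mathcal R^*_\alpha(\mathcal G)\le\mathcal R^*_\alpha(\mathcal P_\kappa)\le C\phi^*_r .$$

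*The upper bound is attained by $\hat F$, which does not depend on $r$.*

## 5. Proofs of the upper bounds

### 5.1. Proof of Proposition 1

Write $x_i=x_i(A)$. We will use the elementary inequality

$$|z-x|\ge\sin(\varepsilon/2)\,(|z|+x),\qquad z\in\mathcal O_\varepsilon,\ x\ge0. \tag{7}$$

*Step 1: linearization.* Fix $w$ with $w^2=z$, and put $d_1=\sqrt p\,w$ and $d_2=\sqrt n\,w$. Define

$$\mathsf H(X)=\begin{pmatrix}0&X\\X^\top&0\end{pmatrix},\qquad M_0=\begin{pmatrix}d_1I_p&0\\0&d_2I_n\end{pmatrix}.$$

The Schur complement formula gives $\det(M_0+\mathsf H(X))=d_2^{\,n-p}q_X(Nz)$. Hence, with $B=(M_0+\mathsf H(A))^{-1}$,

$$F(X):=\frac{q_{A+X}(Nz)}{q_A(Nz)}=\det\big(I_{p+n}+B\,\mathsf H(X)\big).$$

Write $B=B_0+B_1$ with $B_0=M_0^{-1}$. The matrix $B_0$ is diagonal, and $\|B_0\|_F^2=2/|z|$. In the singular bases of $A$, the matrix $B_1$ is the direct sum of a zero block and the blocks

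$$\frac1{z-x_i}\begin{pmatrix}x_i/d_1&-\sqrt{x_i/N}\\-\sqrt{x_i/N}&x_i/d_2\end{pmatrix},\qquad i=1,\dots,p.$$

Using $p\le N\le n$, $|z|\ge1$ and (7), we get

$$\|B_1\|_F^2\le\frac2{p|z|}\sum_i\frac{x_i(x_i+|z|)}{|z-x_i|^2}\le\frac2{|z|}\cdot\frac{\gamma_1}{\sin^2(\varepsilon/2)}. \tag{8}$$

*Step 2: reduction to coefficients.* Expand $F(X)=\sum_{\mathbf m}F_{\mathbf m}X^{\mathbf m}$, where $\mathbf m\in\{0,1,2\}^{p\times n}$ and $F_0=1$. By Lemma 1,

$$R:=\frac{Q_1(Nz;A+\Xi)}{q_A(Nz)}=\sum_{\mathbf m}F_{\mathbf m}\prod_{m_{ij}=1}\xi_{ij}\prod_{m_{ij}=2}(\xi_{ij}^2-1).$$

Put $\theta=1+\varepsilon/4$ and $\nu=\lceil(1+4/\varepsilon)\kappa\rceil\ge2$. For complex $y_0,y_1,y_2$,

$$\mathbf E|y_0+y_1\xi_{ij}+y_2(\xi_{ij}^2-1)|^2\le|y_0|^2+\theta|y_1|^2+\nu|y_2|^2 .$$

Thus the Gram matrix of $(1,\xi_{ij},\xi_{ij}^2-1)$ is dominated by $\operatorname{diag}(1,\theta,\nu)$. Tensor products preserve the order of positive semidefinite matrices. By independence,

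$$\mathbf E|R-1|^2\le\sum_{\mathbf m\ne0}|F_{\mathbf m}|^2\,\theta^{|\mathbf m|}\nu^{d(\mathbf m)}, \tag{9}$$

where $|\mathbf m|$ is the total degree and $d(\mathbf m)$ is the number of entries equal to $2$.

*Step 3: counting.* Call the first $p$ indices row vertices and the last $n$ indices column vertices. By the Cauchy–Binet formula,

$$F(X)=\sum_{|I|=|J|}\det B_{J,I}\sum_{\varsigma:I\to J}\pm\prod_{i\in I}\mathsf H(X)_{i,\varsigma(i)} .$$

Here $\varsigma$ ranges over bijections that send each vertex to a vertex of the other kind. The arcs $i\to\varsigma(i)$ form disjoint directed paths and cycles. There are $l=|I\setminus J|$ paths. Let $\operatorname{cyc}(\varsigma)$ be the number of cycles.

The monomial $X^{\mathbf m}$ produced by $(I,J,\varsigma)$ records this graph without its orientation. Cycles of length two correspond to the entries $m_{ij}=2$. Each path and each longer cycle has two orientations. Therefore exactly $2^{\,l+\operatorname{cyc}(\varsigma)-d(\mathbf m)}$ triples produce this monomial. Applying the Cauchy–Schwarz inequality to each $F_{\mathbf m}$ in (9), we obtain

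$$\mathbf E|R-1|^2\le\sum_{k\ge1}\theta^k\sum_{|I|=|J|=k}2^l\,|\det B_{J,I}|^2\sum_{\varsigma:I\to J}\nu^{\operatorname{cyc}(\varsigma)}. \tag{10}$$

Suppose that $I$ has $k_1$ row vertices and $k_2$ column vertices. The last sum is empty unless $J$ has $k_2$ row vertices and $k_1$ column vertices, in which case $|k_1-k_2|\le l$.

Choose first the images of the row vertices of $I$. There are $k_1!$ choices, and no cycle is formed. Then choose the images of the column vertices one at a time. At each step, at most one choice closes a cycle. Hence

$$\sum_\varsigma\nu^{\operatorname{cyc}(\varsigma)}\le k_1!\prod_{j=1}^{k_2}(j-1+\nu)\le k_1!\,k_2!\,(k+1)^{\nu-1}.$$

With $k_*=\min(k_1,k_2)$, we have $\binom k{k_1}\ge\binom{2k_*}{k_*}\ge2^{k-l}/(k+1)$. So $k_1!\,k_2!\le(k+1)2^{l-k}k!$, and (10) gives

$$\mathbf E|R-1|^2\le\sum_{k\ge1}(k+1)^\nu\Big(\frac\theta2\Big)^kk!\sum_{|I|=|J|=k}4^l\,|\det B_{J,I}|^2. \tag{11}$$

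*Step 4: summation.* Since $B_0$ is diagonal, the polynomial $t\mapsto\det(B_0+tB_1)_{J,I}$ is divisible by $t^l$. The Cauchy–Schwarz inequality and Parseval's identity give

$$4^l\,|\det B_{J,I}|^2\le\frac43\cdot\frac1{2\pi}\int_0^{2\pi}\big|\det(B_0+2e^{it}B_1)_{J,I}\big|^2dt .$$

For any square matrix $G$, the sum $\sum_{|I|=|J|=k}|\det G_{J,I}|^2$ is the $k$th elementary symmetric function of the eigenvalues of $GG^*$. It is therefore at most $\|G\|_F^{2k}/k!$. Substituting in (11) and using (8), we find

$$\mathbf E|R-1|^2\le\frac43\sum_{k\ge1}(k+1)^\nu\varrho^k,\qquad \varrho=\frac\theta2\big(\|B_0\|_F+2\|B_1\|_F\big)^2\le\frac\theta{|z|}\Big(1+\frac{2\sqrt{\gamma_1}}{\sin(\varepsilon/2)}\Big)^2 .$$

Choose $\gamma_1$ so that the last expression is at most $(1+\varepsilon/2)/|z|$. Since $|z|\ge1+\varepsilon$, the series is at most $C/|z|$. ∎

### 5.2. Proof of Proposition 2

Let $W$ be a $p\times n$ matrix, independent of $\Xi$, with i.i.d. entries uniform on $[-\sqrt3,\sqrt3]$. Put

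$$A=\Theta+\sqrt{s/N}\,W,\qquad x_i=x_i(A),\qquad y_i=\frac{s\,\lambda_i(W)}{np},\qquad\Phi_T=\mathbf E_W\sum_{i=1}^ph_T(x_i/v).$$

By (3), $x_{i+r}\le y_i$ and $y_{i+r}\le x_i$. Also $\sum_iy_i\le3s$ and $\mathbf E\sum_iy_i=s$. We compare $S_T(v)$ with $\Phi_T$ and then bound $\Phi_T$.

*Step 1: relative error of $Q_v$.* We have $\mathsf r(A)\le r+3s\le4\gamma_0p$. For $\gamma_0$ small enough, Proposition 1 applies with $\varepsilon=\eta/8$ to every realization of $A$.

For $z\notin[0,\infty)$, define with the principal logarithm

$$\psi(z)=\mathbf E_W\sum_i\log(1-x_i/z),\qquad Z(z)=\sum_i\log(1-x_i/z)-\psi(z).$$

The gradient of $Z(z)$ with respect to $A$ is $-2(NzI_p-AA^\top)^{-1}A$. By (7), for $z\in\mathcal O_{\eta/8}$ its squared Frobenius norm is

$$\frac4N\sum_i\frac{x_i}{|z-x_i|^2}\le\frac C{|z|}.$$

The matrix $W$ is a $2$-Lipschitz image of a standard Gaussian matrix, and $s/N\le1$. By Gaussian concentration, the real and imaginary parts of $Z(z)$ are centred sub-Gaussian variables with variance factor $C/|z|$. Hence

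$$\mathbf E_W|e^{Z(z)}|\le C,\qquad\mathbf E_W|e^{Z(z)}-1|\le C|z|^{-1/2}. \tag{12}$$

Lemma 1 gives $Q_v(\cdot\,;Y)=\mathbf E_WQ_1(\cdot\,;A+\Xi)$. Therefore

$$R(z):=\frac{Q_v(Nz;Y)}{(Nz)^pe^{\psi(z)}}=\mathbf E_W\Big[\frac{Q_1(Nz;A+\Xi)}{q_A(Nz)}\,e^{Z(z)}\Big].$$

Minkowski's inequality, Proposition 1 and (12) show that $\mathbf E|R(z)-1|^2\le C/|z|$ on $\mathcal O_{\eta/8}$.

The function $R$ is holomorphic off $[0,\infty)$. It tends to $1$ at infinity because $Q_v$ is monic and $W$ is bounded. Since $v\ge1-\eta/16$, we have $v\mathcal O_{\eta/4}\subset\mathcal O_{\eta/8}$. Thus Lemma 3 applies to $z\mapsto R(vz)$ with $\varepsilon=\eta/4$.

*Step 2: passage to the roots.* By Lemma 2 and Green's formula, for every $\zeta\in\mathbb C$,

$$H_T(\zeta)=\frac1{2\pi}\int\log|z-\zeta|\,\Delta H_T(z)\,d^2z .$$

Apply this to the points $\zeta_i(v)/(vN)$ and to the points $x_i/v$, where $H_T=h_T$. Subtracting, we get

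$$S_T(v)-\Phi_T=\frac1{2\pi}\int\log|R(vz)|\,\Delta H_T(z)\,d^2z .$$

Lemmas 2 and 3 now give $|S_T(v)-\Phi_T|\le e^{\pi T/2}K_v$, where

$$K_v=C\int_{\mathcal O_{\eta/2}}\big|\log|R(vz)|\big|\,|z|^{-3}\,d^2z,\qquad\mathbf EK_v^{4/3}\le C .$$

*Step 3: bounds on $\Phi_T$.* Use $h_T\le T^{-2}$ for $i\le r$ and $h_T(x)\le Cx$ for $i>r$. This gives $\Phi_T\le r/T^2+Cs$.

For the lower bound we may assume $s>0$, since $h_T\ge0$ on $[0,\infty)$. There is an absolute constant $C_0$ such that the event $\mathcal E=\{\lambda_1(W)\le C_0n\}$ has probability at least $1-2e^{-n}$ [17, Theorem 4.4.5]. We require $(6+2C_0)\gamma_0\le\eta$.

On $\mathcal E$, all $y_i$ are at most $\bar y=C_0s/p\le1/2$. Hence $y_{i+r}\le x_i/v\le1$ for $r<i\le p-r$. Let $f(x)=\min(x,c_1/T^2)$, with $c_1$ from Lemma 2. This function is concave and nondecreasing, so on $\mathcal E$,

$$\sum_ih_T(x_i/v)\ge(1-4\eta)\sum_{i>2r}f(y_i)\ge(1-4\eta)\frac{f(\bar y)}{\bar y}\Big(\sum_iy_i-2r\bar y\Big).$$

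We have $\mathbf E[\mathbf 1_{\mathcal E}\sum_iy_i]\ge s(1-6e^{-n})$, and $e^{-n}\le\gamma_0$ because $n\ge1/\gamma_0$. Also $2r\bar y\le2C_0\gamma_0s$. It follows that

$$\Phi_T\ge(1-5\eta)\,\frac{s\,f(\bar y)}{\bar y}=(1-5\eta)\min\Big(s,\frac{c_1p}{C_0T^2}\Big).$$

Take $c_0=c_1/C_0$. ∎

### 5.3. Proof of Proposition 3

Let $\sigma=1$ and $\mu_i=\lambda_i(\Xi)-n$. Then

$$\mathbf E\Big(\sum_i\mu_i\Big)^2\le\kappa np,\qquad\mathbf E\sum_i\mu_i^2=\mathbf E\|\Xi\Xi^\top-nI_p\|_F^2\le\kappa np^2 .$$

Since $r\le k$, inequality (3) gives $\mu_{i+r}\le\lambda_i(Y)-n\le\mu_{i-r}$ for $k<i\le p-k$. Any sum of $p-2k$ of the $\mu_i$ differs from the full sum by at most $(2k\sum_i\mu_i^2)^{1/2}$. As $1\le k\le\gamma p\le p/4$,

$$\mathbf E|\tilde\sigma^2-1|\le\frac{2\sqrt\kappa}N\big(1+\sqrt{2kp}\big)\le6\sqrt{\kappa\gamma}\,\frac pN .\qquad∎$$

### 5.4. Proof of Theorem 1

Divide $Y$ by $\sigma$ and every grid point by $\sigma^2$. This leaves the statistics $S_T$ unchanged and turns $\mathcal V_T$ into another deterministic geometric grid with the same ratio. We use only the ratio, so we may assume $\sigma=1$.

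*Two events.* Let $\mathcal A=\{|\tilde\sigma^2-1|\le\beta p/N\}$. By Proposition 3, $\mathbf P(\mathcal A^c)\le6\sqrt\kappa\,\gamma^{1/6}\le\alpha/2$ for small $\gamma$.

For $L\ge1$, let $\mathcal B$ be the event that

$$e^{\pi T/2}K_v\le\frac\eta{2T^2}(b_T+s+L)$$

for all integers $T\ge1$ and all $v=1-s/N\in\mathcal V_T$ with $0\le s\le\gamma_0p$. For given $T$, consecutive values of $s$ differ by at least $b_T/2$. Markov's inequality gives

$$\mathbf P(\mathcal B^c)\le C\sum_{T\ge1}\sum_{j\ge1}\Big(\frac{T^2e^{\pi T/2}}{jb_T+L}\Big)^{4/3}.$$

The series converges for $L=0$. By dominated convergence, we can fix $L=L(\eta,\kappa,\alpha)$ so that $\mathbf P(\mathcal B^c)\le\alpha/2$. This choice does not involve $\gamma$. From now on we work on $\mathcal A\cap\mathcal B$ and take $\gamma$ small enough. In particular, $4\beta\le\gamma_0$ and $\beta<c_0/10$.

*Lower deviation.* Let $(T,v)$ be admissible. If $v\ge1-L/N$, the value of this pair in (6) is at least $1-L/N$. Otherwise $v=1-s/N$ with $L<s\le4\beta p$, and Proposition 2 yields

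$$U_T(v)\ge(1-5\eta)\min\Big(s,\frac{c_0p}{T^2}\Big)-\frac{\eta s}{T^2}.$$

If $s>c_0p/T^2$, the right side is at least $(c_0/2-4\beta)p/T^2>\beta p/T^2$, contradicting (5). Hence $U_T(v)\ge(1-6\eta)s$. Since $v\ge1-\eta$, the value of the pair is at least $v+s/N=1$. Thus every admissible pair has value at least $1-L/N$.

*Upper deviation.* Choose

$$T=\Big\lceil\frac{2\log(er)}{\pi(1+2\eta)}\Big\rceil,\qquad\text{so that}\qquad b_T\le Cr^{(1+\eta)/(1+2\eta)}.$$

Let $v=1-s/N$ be the largest point of $\mathcal V_T$ not exceeding $1$. Then $s\le b_T\le C\gamma p\le\beta p$, so the second condition in (5) holds. Since $T^2b_T=o(r)$ as $r\to\infty$, Proposition 2 gives

$$U_T(v)\le\frac r{T^2}+Cb_T+L\le(1+\eta)\frac r{T^2}+C .$$

In particular $T^2U_T(v)\le Cr\le C\gamma p\le\beta p$, and the pair is admissible. Therefore

$$\hat\sigma^2-1\le\frac{(1+\eta)(1+2\eta)^2}{1-7\eta}\cdot\frac{\pi^2}4\,\phi_r+\frac CN .$$

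The first factor is at most $1+50\eta$ for $\eta\le1/10$. ∎

### 5.5. Proof of the upper bounds in Theorems 4 and 5

In the spiked covariance model, the data matrix has the law of $\Gamma^{1/2}G+\sigma\Xi$, where $G$ and $\Xi$ are independent standard Gaussian matrices. Conditionally on $G$, this is model (1), up to transposition. Hence Theorem 1 applies, and $\mathcal R^{\rm cov}_\alpha\le\mathcal R_\alpha(\mathcal G)$.

For Theorem 5, write

$$\|Y\|_F^2-np\,\hat\sigma^2=\|\Theta\|_F^2+2\sigma\langle\Theta,\Xi\rangle+\sigma^2(\|\Xi\|_F^2-np)-np(\hat\sigma^2-\sigma^2).$$

For $x>0$ we have $|(x^2+y+z)_+^{1/2}-x|\le|y|/x+|z|^{1/2}$. Thus

$$\frac{|\hat F-\|\Theta\|_F|}\sigma\le\frac{2|\langle\Theta,\Xi\rangle|}{\|\Theta\|_F}+\big|\|\Xi\|_F^2-np\big|^{1/2}+N\Big|\frac{\hat\sigma^2}{\sigma^2}-1\Big|^{1/2},$$

where the first term is absent if $\Theta=0$. By Chebyshev's inequality, the first two terms are at most $CN^{1/2}$ with probability at least $1-\alpha/2$. By Theorem 1 at level $\alpha/2$, the third is at most $CN\phi_r^{1/2}=C\phi_r^*$. ∎

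## 6. Proofs of the lower bounds

We use compound Poisson priors. Let $\mu=\mu_+-\mu_-$ be a finite signed measure on $(0,1)$, let $\Lambda>0$, and let $\tau\ge0$ be a random variable with mean $\rho\in(0,1)$. Define

$$\Theta_\pm=\sum_i\sqrt{Nx_i\tau_i}\;\mathbf a_i\mathbf b_i^\top,\qquad\delta=\frac{\rho\Lambda}N . \tag{13}$$

Here $(x_i)$ is a Poisson process with intensity $\Lambda\mu_\pm$, the $\tau_i$ are copies of $\tau$, and $\mathbf a_i,\mathbf b_i$ are uniform on the unit spheres of $\mathbb R^p,\mathbb R^n$. All these variables are independent. With $\Xi$ standard Gaussian, let $\mathbb P_+$ be the law of $\Theta_++\Xi$, and let $\mathbb P_-$ be the law of $\Theta_-+\sqrt{1+\delta}\,\Xi$.

Limits in this section are taken as $r\to\infty$ and are uniform in $n\ge p\ge r$.

### 6.1. Proof of Theorem 2

Fix $\rho\in(0,1)$, and take

$$\tau\equiv\rho,\qquad T=\frac2\pi\log(er),\qquad\Lambda=\frac{\rho r}{T^2}.$$

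Let $\mu$ be the measure in Lemma 4(i). The number of terms in (13) is Poisson with mean at most $\rho r$, so $\mathbf P(\operatorname{rank}\Theta_\pm>r)\to0$. By Lemma 6 with $\bar\rho=\rho$,

$$V(\mathbb P_+,\mathbb P_-)\le C\Lambda Te^{-\pi T/2}\le C/T\to0 .$$

Moreover, $\delta=\rho^2\pi^2\phi_r/4\to0$.

Let $\delta'<\delta/(2+\delta)$. For any estimator $\hat T$, the events $\{|\hat T-1|\le\delta'\}$ and $\{|\hat T/(1+\delta)-1|\le\delta'\}$ are disjoint. Hence the maximal probability of a relative error larger than $\delta'$ is at least

$$\tfrac12\big[1-V(\mathbb P_+,\mathbb P_-)-\mathbf P(\operatorname{rank}\Theta_+>r)-\mathbf P(\operatorname{rank}\Theta_->r)\big].$$

This tends to $1/2>\alpha$. Thus $\mathcal R_\alpha(\mathcal G)\ge\delta/(2+\delta)$ for large $r$. Letting $\rho\uparrow1$ proves the second assertion.

For bounded $r$, it remains to prove a lower bound $c/N$. Compare $\sigma^2=1$ with $\sigma^2=1+c/N$ at $\Theta=0$. The Kullback–Leibler divergence is at most $c^2/4$. For small $c$, Pinsker's inequality and the same testing argument complete the proof. ∎

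### 6.2. Proof of the lower bound in Theorem 4

Repeat Section 6.1 with $\tau$ distributed as $\rho\chi^2_m/m$. A uniform unit vector in $\mathbb R^m$, multiplied by the square root of an independent $\chi^2_m$ variable, is standard Gaussian. Thus $\mathbb P_\pm$ are mixtures of spiked covariance models with

$$\Gamma=\frac{N\rho}m\sum_ix_i\,\mathbf e_i\mathbf e_i^\top,$$

where $\mathbf e_i$ is the factor, $\mathbf a_i$ or $\mathbf b_i$, that corresponds to the dimension $d$.

Apply Lemma 6 with $\bar\rho=(1+\rho)/2$. We have $\mathbf P(\tau>\bar\rho)\le e^{-cm}$, $\mathbf E\tau^2\le3$ and $\Lambda(1+\|\mu\|)\le Cr$. The additional term in that lemma is therefore at most $Cre^{-cm/2}$, which tends to zero because $m\ge r$. The rest of the proof is unchanged. ∎

### 6.3. Proof of the lower bound in Theorem 5

Take $\tau\equiv1/2$, $T=(4/\pi)\log(er)$, $\Lambda=r/(2T^2)$, and the measure $\mu$ of Lemma 4(ii). As in Section 6.1, $V(\mathbb P_+,\mathbb P_-)\to0$, $\delta\to0$, and both ranks are at most $r$ with probability tending to one.

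Put $m_\pm=\int x\,d\mu_\pm$. Then $m_\pm\le6$ and $m_+-m_-\to1$. We have

$$\frac2N\|\Theta_\pm\|_F^2=\sum_ix_i+\sum_{i\ne j}\sqrt{x_ix_j}\,\langle\mathbf a_i,\mathbf a_j\rangle\langle\mathbf b_i,\mathbf b_j\rangle .$$

This variable has mean $\Lambda m_\pm$ and variance at most $\Lambda m_\pm+2\Lambda^2m_\pm^2/(np)$. Since $\Lambda\to\infty$,

$$\|\Theta_\pm\|_F=\sqrt{N\Lambda/2}\,\big(\sqrt{m_\pm}+o_P(1)\big).$$

The two norms concentrate around values separated by at least $c\sqrt{N\Lambda}$, which is of order $\phi_r^*$. The testing argument of Section 6.1 gives the bound for large $r$.

For bounded $r$, take $\sigma=1$ and compare $\Theta=0$ with $\Theta=\sqrt{Nx}\,\mathbf a\mathbf b^\top$. By Lemma 5, the chi-square divergence is at most $x^2/(1-x^2)$. A small constant $x$ gives the lower bound $cN^{1/2}$. ∎

## 7. Lemmas

### 7.1. Lemmas for the upper bounds

**Lemma 1.** *As a polynomial in $A$, $q_A(z)$ has degree at most two in each entry, and*

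$$Q_v(z;A)=\prod_{i,j}\Big(1-\frac v2\,\frac{\partial^2}{\partial A_{ij}^2}\Big)q_A(z).$$

*If $W$ has independent centred entries of variance one, then $\mathbf E\,Q_v(z;A+\sqrt t\,W)=Q_{v-t}(z;A)$ for $0\le t\le v$.*

*Proof.* We have $q_A(z)=\sum_k(-1)^ke_kz^{p-k}$, where $e_k$ is the sum of the squared $k\times k$ minors of $A$. Each minor is affine in each entry, which proves the claim about degrees.

Let $\Delta_A$ be the Laplacian in the entries of $A$. Applying $\frac12\Delta_A$ to a squared minor gives the sum of its squared cofactors. Thus

$$\tfrac12\Delta_Ae_k=(p-k+1)(n-k+1)e_{k-1}.$$

Since $\mathcal Dz^{p-k}=(p-k)(n-k)z^{p-k-1}$, we get $\frac12\Delta_Aq_A=-\mathcal Dq_A$. The two operators commute, so $Q_v=e^{-v\Delta_A/2}q_A$, which is the stated product.

Finally, on polynomials of degree at most two in each entry, averaging over $\sqrt t\,W$ acts as $e^{t\Delta_A/2}$. ∎

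**Lemma 2.** *The function $h_T$ is holomorphic on $\Omega$. There exist $c_1,C>0$ depending only on $\eta$ such that, for all $T\ge1$:*

1. *$0\le h_T(x)\le\min(T^{-2},Cx)$ for $x\ge0$, and $h_T(x)\ge(1-4\eta)\min(x,c_1/T^2)$ for $0\le x\le1$.*
2. *$H_T$ is smooth, and its derivatives of order $j\le2$ are bounded by $Ce^{\pi T/2}(1+|z|)^{-1-j}$. Its Laplacian vanishes outside $\mathcal O_{\eta/2}$.*

*Proof.* The function $u$ is holomorphic and odd on $\{w:w^2\in\Omega\}$, and $g$ is entire and even. Hence $h_T$ is well defined and holomorphic.

We claim that $|\operatorname{Im}u(\sqrt z)|\le\pi/4$ on $\Omega$. If $|w|^2<1+2\eta$, then $\omega w$ and $\bar\omega w$ lie in the unit disc, where $|\operatorname{Im}\operatorname{artanh}|<\pi/4$. If $|\arg w|<\eta/2$, they lie in the upper and lower half-planes, respectively. The imaginary parts of the two artanh terms then lie in $(0,\pi/2)$ and $(-\pi/2,0)$, which proves the claim.

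The identity $\operatorname{artanh}\zeta=\pm i\pi/2+\operatorname{artanh}(1/\zeta)$, valid for $\pm\operatorname{Im}\zeta>0$, shows that $u(w)=O(1/|w|)$ at infinity in this sector. Therefore $|u(\sqrt z)|^2\le C\min(|z|,1/|z|)$ on $\Omega$. Since $|g(y)|\le C|y|^2e^{2|\operatorname{Im}y|}$,

$$|h_T(z)|\le Ce^{\pi T/2}(1+|z|)^{-1},\qquad z\in\Omega .$$

Each $z$ in the support of $\chi$ is the centre of a disc of radius $c(1+|z|)$ contained in $\Omega$. The derivatives of $\chi$ of order $j$ are $O((1+|z|)^{-j})$. Cauchy's estimates give the bounds in item 2. Outside $\mathcal O_{\eta/2}$ we have $\chi=1$, so $H_T$ is harmonic there.

For $w>0$, we have $u(w)=\frac12\log|(1+\omega w)/(1-\omega w)|>0$. Also $u'(0)^2=(1-\eta)^2\cos^2\eta>1-3\eta$. Hence $u(\sqrt x)^2\ge(1-3\eta)\min(x,c)$ on $[0,1]$.

On the real line, $0\le g(y)\le\min(1,Cy^2)$, and $g(y)/y^2\to1-2\eta/3$ as $y\to0$. Moreover, $g$ is bounded away from zero outside each neighbourhood of the origin. Thus $g(y)\ge(1-\eta)\min(y^2,c)$, and item 1 follows. ∎

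**Lemma 3.** *Let $0<\varepsilon\le1/5$. Let $R$ be a random holomorphic function on $\mathbb C\setminus[0,\infty)$ that tends to $1$ at infinity and satisfies $\mathbf E|R(z)-1|^2\le C_1/|z|$ on $\mathcal O_\varepsilon$. Then*

$$\mathbf E\Big(\int_{\mathcal O_{2\varepsilon}}\big|\log|R(z)|\big|\,|z|^{-3}\,d^2z\Big)^{4/3}\le C,$$

*where $C$ depends only on $\varepsilon$ and $C_1$.*

*Proof.* Let $f=\log|R|$, with positive and negative parts $f_\pm$. Since $f_+\le\log(1+|R-1|)$, every moment of $f_+(z)$ is bounded uniformly on $\mathcal O_\varepsilon$. The task is to control $f_-$.

The map $\varphi(\zeta)=-2-\zeta^{3/2}$ sends the closed right half-plane into $\{|z|\ge\sqrt2,\ |\arg z|\ge\pi/4\}\subset\mathcal O_{2\varepsilon}$. The function $R\circ\varphi$ is bounded and continuous on this half-plane and holomorphic in its interior. With $P_y(t)=y/(\pi(y^2+t^2))$, we therefore have

$$f(\varphi(y))\le\int f(\varphi(it))P_y(t)\,dt,\qquad y>0 .$$

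For $y\ge1$ we have $P_1\le yP_y$, and so

$$I:=\int f_-(\varphi(it))P_1(t)\,dt\le y\big[G_y+f_-(\varphi(y))\big],\qquad G_y=\int f_+(\varphi(it))P_y(t)\,dt .$$

Every moment of $G_y$ is bounded uniformly in $y$. Let $j_*$ be the first integer $j\ge0$ with $|R(\varphi(2^j))|\ge1/2$. It is finite, and Chebyshev's inequality at the preceding point gives $\mathbf P(j_*=j)\le C2^{-3j/2}$. By Hölder's inequality,

$$\mathbf EI^{4/3}\le\sum_{j\ge0}2^{4j/3}\,\mathbf E\big[(G_{2^j}+1)^{4/3}\mathbf 1_{j_*=j}\big]\le C\sum_{j\ge0}2^{4j/3}\big(2^{-3j/2}\big)^{9/10}\le C .$$

Let $\mathcal K=\mathcal O_{2\varepsilon}\cap\{|z|\le4\}$. This set contains $\varphi(it)$ for $|t|\le1$, so $\inf_{\mathcal K}f_-\le2I$. Let $D$ be the interior of $\mathcal O_{3\varepsilon/2}\cap\{|z|\le5\}$, and put $M=\sup_Df_+$. The mean value inequality for $|R-1|^2$ gives $\mathbf EM^2\le C$.

We use the standard fact that a subharmonic function $f_0\le0$ on the connected open set $D$ satisfies

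$$\int_{\mathcal K}|f_0|\,d^2z\le C\inf_{\mathcal K}|f_0| .$$

Indeed, the mean of $|f_0|$ over a disc is at most its value at the centre. Each subdisc of comparable radius then contains a point where $|f_0|$ is at most a constant times that value. Iterating along chains of discs of bounded length proves the inequality.

Taking $f_0=f-M$, we see that $\int_{\mathcal K}|f|\,d^2z\le C(M+I)$ has a bounded moment of order $4/3$.

For every integer $k\ge0$, the function $R(2^k\,\cdot)$ satisfies the same hypotheses. Hence $J_k=\int_{\mathcal K}|f(2^kz)|\,d^2z$ satisfies $\mathbf EJ_k^{4/3}\le C$. The sets $2^k\mathcal K$ cover $\mathcal O_{2\varepsilon}$, so the integral in the lemma is at most $\sum_k2^{-k}J_k$. Minkowski's inequality completes the proof. ∎

### 7.2. Lemmas for the lower bounds

The next lemma comes from a second-derivative version of M. Riesz's interpolation formula. For a finite signed measure $\mu$ on $(0,1)$, write $\|\mu\|$ for its total variation norm and

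$$\epsilon(\mu)=\sup_{k\ge1}\Big|\int x^k\,d\mu-\mathbf 1_{k=1}\Big| .$$

**Lemma 4.** *Let $T\ge1$. For each of the following two conditions, there is a signed measure $\mu$ that satisfies it and whose positive and negative parts have mass at most $T^2$:*

*(i) $\epsilon(\mu)\le CTe^{-\pi T/2}$;*

*(ii) $\epsilon(\mu)\le CTe^{-\pi T/4}$ and $\int x\,d|\mu|\le6$.*

*The constant $C$ is absolute.*

*Proof.* Let $f$ be even, holomorphic and bounded by $M$ on the closed strip $|\operatorname{Im}t|\le\pi/4$, with $f(0)=0$. Put $t_j=\pi j/(2T)$. The function

$$\frac{2Tf(t)}{t^2\sin(2Tt)}$$

has residue $f''(0)/2$ at zero and residue $(-1)^jf(t_j)/t_j^2$ at $t_j$ for $j\ne0$.

Integrate it around rectangles with horizontal sides on $\operatorname{Im}t=\pm\pi/4$ and vertical sides midway between poles. The contribution of the vertical sides tends to zero. On the horizontal sides, $|\sin(2Tt)|\ge\sinh(\pi T/2)$. Therefore

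$$\Big|\frac{f''(0)}2-\sum_{j\ge1}\frac{2(-1)^{j+1}}{t_j^2}f(t_j)\Big|\le\frac{8TM}{\pi\sinh(\pi T/2)}. \tag{14}$$

Take $w\equiv1$ for (i), and $w(t)=\big(\sin(Tt/2)/(Tt/2)\big)^2$ for (ii). Define

$$\mu=\sum_{j\ge1}\frac{2(-1)^{j+1}w(t_j)}{t_j^2}\,\delta_{\tanh^2t_j}.$$

Since $0\le w(t_j)\le1$, both parts have mass at most $(8T^2/\pi^2)\sum_{j\text{ odd}}j^{-2}=T^2$.

On the strip, $|\tanh t|\le1$, and in case (ii) $|w(t)|\le e^{\pi T/4}$. Applying (14) to $f=w\tanh^{2k}$ gives the bounds on $\epsilon(\mu)$. In case (ii),

$$\int x\,d|\mu|\le2\sum_jw(t_j)\le2\sum_j\Big(\frac4{\pi j}\Big)^2<6 .\qquad∎$$

**Lemma 5.** *Let $\mathbb G$ be the standard Gaussian law on $\mathbb R^{p\times n}$. Let $L_x$ be the density with respect to $\mathbb G$ of $\sqrt{Nx}\,\mathbf a\mathbf b^\top+\Xi$, where $\Xi\sim\mathbb G$ and the uniform unit vectors $\mathbf a,\mathbf b$ are independent. Then*

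$$L_x=1+\sum_{k\ge1}x^k\ell_k,$$

*where the $\ell_k$ are centred and orthogonal in $L^2(\mathbb G)$, $\|\ell_k\|_{L^2(\mathbb G)}\le1$, and $\ell_1(y)=(\|y\|_F^2-np)/(2N)$.*

*Proof.* Expand $L_x(y)=\mathbf E\exp(\sqrt{Nx}\,\mathbf a^\top y\mathbf b-Nx/2)$ in Hermite polynomials. Odd terms vanish by symmetry, and

$$\ell_k(y)=\frac{N^k}{(2k)!}\,\mathbf E\,He_{2k}(\mathbf a^\top y\mathbf b).$$

This gives orthogonality and the formula for $\ell_1$. With independent copies $\mathbf a',\mathbf b'$,

$$\|\ell_k\|^2_{L^2(\mathbb G)}=\frac{(np)^k}{(2k)!}\,\mathbf E\langle\mathbf a,\mathbf a'\rangle^{2k}\,\mathbf E\langle\mathbf b,\mathbf b'\rangle^{2k}\le\frac{((2k-1)!!)^2}{(2k)!}\le1 .\qquad∎$$

The last lemma reduces the comparison of the two priors to a calculation with one rank-one component.

**Lemma 6.** *The laws $\mathbb P_\pm$ defined in Section 6 satisfy, for every $\bar\rho\in(0,1)$,*

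$$V(\mathbb P_+,\mathbb P_-)\le\frac{\Lambda\,\epsilon(\mu)}{\sqrt{1-\bar\rho^2}}+\Lambda\,\mathbf E\big[(2\|\mu\|+\tau)\mathbf 1_{\tau>\bar\rho}\big].$$

*Proof.* For $t\in[0,1]$, consider the sum (13) with intensity $\Lambda(t\mu_++(1-t)\mu_-)$. Add an independent Gaussian matrix with entries of variance $(1-t)\delta$, and call the resulting law $\Pi_t$. Then $\Pi_0*\mathbb G=\mathbb P_-$ and $\Pi_1*\mathbb G=\mathbb P_+$.

The characteristic exponent of $\Pi_t$ is affine in $t$. Differentiating the characteristic function of $\Pi_t*\mathbb G$ and integrating over $[0,1]$ gives

$$\mathbb P_+-\mathbb P_-=\int_0^1\Pi_t*\mathbb S\,dt,$$

where the finite signed measure $\mathbb S$ has density

$$\frac{d\mathbb S}{d\mathbb G}(y)=\Lambda\,\mathbf E_\tau\!\int(L_{x\tau}(y)-1)\,\mu(dx)-\frac\delta2\big(\|y\|_F^2-np\big).$$

Since $\delta N=\Lambda\mathbf E\tau$, this density equals $\Lambda\mathbf E_\tau D_\tau$, with

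$$D_\tau=\int(L_{x\tau}-1)\,\mu(dx)-\tau\ell_1 .$$

Convolution with a probability measure does not increase the total variation norm. Hence $V(\mathbb P_+,\mathbb P_-)\le\Lambda\mathbf E_\tau\|D_\tau\|_{L^1(\mathbb G)}$.

We always have $\|D_\tau\|_{L^1(\mathbb G)}\le2\|\mu\|+\tau$. If $\tau\le\bar\rho$, Lemma 5 gives

$$\|D_\tau\|^2_{L^2(\mathbb G)}\le\sum_{k\ge1}\tau^{2k}\Big(\int x^k\,d\mu-\mathbf 1_{k=1}\Big)^2\le\frac{\epsilon(\mu)^2}{1-\bar\rho^2}.$$

Combining the two cases proves the lemma. ∎

## References

[1] O. Arizmendi, P. Tarrago and C. Vargas. Subordination methods for free deconvolution. *Ann. Inst. H. Poincaré Probab. Statist.* 56, 2020.

[2] C. Bordenave, D. Chafaï and D. García-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* 182, 2022.

[3] T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. *Ann. Statist.* 39, 2011.

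[4] L. Comminges, O. Collier, M. Ndaoud and A. B. Tsybakov. Adaptive robust estimation in sparse vector model. *Ann. Statist.* 49, 2021. arXiv:1802.04230.

[5] M. Gavish and D. L. Donoho. The optimal hard threshold for singular values is $4/\sqrt3$. *IEEE Trans. Inform. Theory* 60, 2014.

[6] A. Gribinski and A. W. Marcus. A rectangular additive convolution for polynomials. *Combinatorial Theory* 2, 2022.

[7] B. C. Hall and C.-W. Ho. The heat flow conjecture for polynomials and random matrices. arXiv:2202.09660.

[8] Z. T. Ke, Y. Ma and X. Lin. Estimation of the number of spiked eigenvalues in a covariance matrix by bulk eigenvalue matching analysis. *J. Amer. Statist. Assoc.* 118, 2023.

[9] S. Kotekal and C. Gao. Optimal estimation of the null distribution in large-scale inference. arXiv:2401.06350.

[10] S. Kritchman and B. Nadler. Determining the number of components in a factor model from limited noisy data. *Chemometr. Intell. Lab. Syst.* 94, 2008.

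[11] O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 1999.

[12] M. Maïda, T. D. Nguyen, T. M. Pham Ngoc, V. Rivoirard and V. C. Tran. Statistical deconvolution of the free Fokker–Planck equation at fixed time. arXiv:2006.11899.

[13] A. W. Marcus, D. A. Spielman and N. Srivastava. Finite free convolutions of polynomials. *Probab. Theory Related Fields* 182, 2022.

[14] D. Passemier, Z. Li and J. Yao. On estimation of the noise variance in high dimensional probabilistic principal component analysis. *J. R. Stat. Soc. Ser. B* 79, 2017.

[15] A. Shabalin and A. Nobel. Reconstruction of a low-rank matrix in the presence of Gaussian noise. *J. Multivariate Anal.* 118, 2013.

[16] S. Thépaut and N. Verzelen. Optimal estimation of Schatten norms of a rectangular matrix. arXiv:2111.13551.

[17] R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.

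[18] L. Ying. Sparse free deconvolution under unknown noise level via eigenmatrix. arXiv:2501.04599.
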